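\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lm}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ko}{K^{\circ}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\begin{document}
\title[Classification of Integrable Scalar Lattice Equations]{Classification of Integrable Scalar Lattice Equations of Arbitrary Order}
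\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Integrable lattice, Miura-type transformation, root system, fractional Volterra hierarchy, discrete Sawada--Kotera hierarchy, generalized Frobenius manifold}

\begin{abstract}
We classify, up to Miura-type transformations, the scalar lattice equations of arbitrary order that have infinitely many symmetries and whose long wave limit is a genuinely nonlinear Hopf equation. Each of them is equivalent to a flow of the discrete Burgers hierarchy, of a fractional Volterra (Bogoyavlensky) hierarchy with rational parameters, or of a discrete Sawada--Kotera hierarchy. No Hamiltonian structure, Lax pair or polynomial ansatz is assumed. It follows that the manifold with potential $v^4/12$ is the only one-dimensional generalized Frobenius manifold whose topological deformation contains such a lattice.
\end{abstract}

\maketitle
\tableofcontents

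\section{Introduction}

The theory of Dubrovin and Zhang \cite{DZ} treats an integrable hierarchy as a formal deformation of a system of hydrodynamic type, considered up to Miura-type transformations. Some of the most useful hierarchies of this theory turn out to be lattice equations. The special cubic Hodge integrals are governed by the fractional Volterra hierarchy \cite{LZZ,LYZZ}. For generalized Frobenius manifolds with non-flat unity \cite{LQZ1}, Liu, Qu, Wang and Zhang \cite{LQWZ} solved the loop equation, and found that the one-dimensional manifold with potential $v^4/12$ produces the Volterra and the $q$-deformed KdV hierarchies. One would like to know how many such lattices there are.

This leads to a classical problem: to classify the equations
\begin{equation}\label{lat}
u_t=f(u_{-m},\dots,u_m),\qquad u_j=\Lm^ju,
\end{equation}
that have infinitely many symmetries. Here $\Lm$ is the shift operator. Yamilov solved it for $m=1$, see \cite{Yam}. Garifullin, Yamilov and Levi \cite{GYL1,GYL2} treated quasi-linear equations with $m=2$. Necessary conditions for integrability in any order were given by Adler \cite{Adl} and by Mikhailov, Novikov and Wang \cite{MNW}, and the latter authors classified a quasi-linear family with $m=3$. For homogeneous polynomial differential equations Sanders and Wang \cite{SW} obtained a classification valid in all orders. As far as we know, no result of that kind has been available for lattices.

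We solve the problem, in all orders and up to Miura-type transformations, for the equations \eqref{lat} whose long wave limit is $u_t=\sigma(u)u_x$ with non-constant $\sigma$. The answer, Theorem \ref{main}, consists of the discrete Burgers hierarchy and of the hierarchies with the Lax operators
\[
L=\Lm^a+w\Lm^{-b},\qquad L=(\Lm^b+w)^{-1}(w\Lm^b+1)\Lm^a,\qquad \gcd(a,b)=1,
\]
possibly placed on a sublattice. The first series consists of the Bogoyavlensky hierarchies, that is, of the local flows of the fractional Volterra hierarchies with rational parameters. The second consists of the discrete Sawada--Kotera hierarchies of Adler and Postnikov \cite{AP}. We also deduce which of these lattices can arise from Hodge integrals and from generalized Frobenius manifolds.

The main step is to show that the three-wave resonances of \eqref{lat} form a finite root system. Since there is only one linear wave for each wave number, this root system must be of type $A$, and the associated spectral curve has at most four monomials.

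Several of our tools are borrowed. Expansions in interacting linear waves go back to \cite{Ros}, and the study of resonances of integrable equations to Zakharov and Schulman \cite{ZS}. We use them in the symbolic form of \cite{SW,MNW}. The link between cancellation of poles and root systems is familiar from affine Toda field theory, see \cite{DP}. The vector field $\nabla$ below is an analogue of the L\"owner flows of \cite{GT}. Our last step is a special case of the principle, conjectured in \cite{LZ,ALM}, that the quasilinear part of an integrable deformation determines it. A related uniqueness theorem for tau-symmetric deformations was proved in \cite{HI}.

Sect.\,2 describes the three families and states the main theorem. Sect.\,3 studies the interaction of linear waves, and Sect.\,4 constructs the root system and the spectral curve. The dispersion laws are determined in Sect.\,5, and the Miura-type transformation is built in Sect.\,6. Sect.\,7 contains the applications, and Sect.\,8 lists what remains open.

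\section{Integrable lattice hierarchies}

In this section we fix the class of equations, state the classification, and compute the dispersion laws of the hierarchies that appear in it.

\subsection{Admissible lattices}
Let $U\subset\bbC$ be a disc and $\cO$ the ring of holomorphic functions on it. We replace $U$ by a smaller disc whenever necessary. A \emph{lattice flow} is an equation \eqref{lat} with $f$ holomorphic near the diagonal $\{(u,\dots,u)\mid u\in U\}$. A \emph{symmetry} of it is a lattice flow, of any order, that commutes with it. Its \emph{dispersion law} is
\[
\om(z)=\sum_j\frac{\p f}{\p u_j}(u,\dots,u)\,z^j\in\cO[z,z^{-1}].
\]
We write $z=e^k$, and a prime stands for $z\p_z=\p_k$. A function $\varphi$ is called \emph{odd} if $\varphi(1/z)=-\varphi(z)$. We call \eqref{lat} \emph{admissible} if
\begin{enumerate}[(C1)]
\item $f(u,\dots,u)=0$ for all $u\in U$;
\item the velocity $\sigma=\om'(1)$ is a non-constant function of $u$;
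\item the space of its symmetries is infinite dimensional.
\end{enumerate}
An admissible lattice is called \emph{dispersive} if $\om''(1)$ vanishes identically, and \emph{viscous} otherwise.

If we put $\Lm=e^{\ve\p_x}$ and rescale the time, then \eqref{lat} becomes a formal deformation $u_t=\sigma(u)u_x+O(\ve)$ of the Hopf equation. Two such deformations are \emph{equivalent} if they are related by a Miura-type transformation
\[
w=\phi(u)+\sum_{i\ge1}\ve^iM^{[i]}(u;u_x,\dots,u^{(i)}),\qquad \p_u\phi\ne0,
\]
where $\phi\in\cO$ and $M^{[i]}$ is a differential polynomial of degree $i$ with coefficients in $\cO$. Such a transformation changes the dispersion law only by the substitution $w=\phi(u)$.

\subsection{The classification theorem}
Let $a\le b$ be coprime positive integers and $n=a+b$. We consider the following commutative hierarchies.

\smallskip
\noindent $\bullet$ The \emph{discrete Burgers hierarchy} $\mathsf B$ is the image of the linear flows $\psi_{t_p}=\Lm^p\psi$, $p\in\bbZ\setminus\{0\}$, under $w=\Lm\psi/\psi$. Its dispersion laws are $w^p(z^p-1)$.

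\smallskip
\noindent $\bullet$ The \emph{Bogoyavlensky hierarchy} $\mathsf V_{a,b}$ \cite{Bog,LZZ} is given by
\[
L=\Lm^a+w\Lm^{-b},\qquad L_{t_p}=[(L^{pn})_+,L],\quad p\ge1.
\]
Explicitly, $w_{t_p}=w(1-\Lm^{-b})\res L^{pn}$, where $\res$ is the coefficient of $\Lm^0$. The Volterra hierarchy is $\mathsf V_{1,1}$.

\smallskip
\noindent $\bullet$ The \emph{discrete Sawada--Kotera hierarchy} $\mathsf S_{a,b}$, $n\ge3$, is given by
\[
L=(\Lm^b+w)^{-1}(w\Lm^b+1)\Lm^a,\qquad L_{t_p}=[\pi_+(L^{pb}),L],\quad p\ge1.
\]
Here $L$ is expanded in powers of $\Lm^{-1}$. The operator $\pi_+(G)$ is the unique difference operator $F\cdot(\Lm^b-\Lm^{-b})$, with $F$ self-adjoint and involving only powers of $\Lm^b$, such that $G-\pi_+(G)$ has no positive powers of $\Lm$. By \cite[Theorem 4]{AP} these equations define commuting lattice flows for $w$.

\smallskip
A \emph{flow} of one of these hierarchies is a finite linear combination of the $\p/\p t_p$ with constant coefficients. A \emph{dilation} of a hierarchy is obtained by replacing $\Lm$ with $\Lm^d$ for an integer $d\ge1$.

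\begin{thm}\label{main}
Let \eqref{lat} be an admissible lattice. Then, over a smaller disc, there is a Miura-type transformation that takes \eqref{lat} and all its symmetries to flows of
\begin{enumerate}[(i)]
\item the hierarchy $\mathsf B$, if \eqref{lat} is viscous;
\item a dilation of one of the hierarchies $\mathsf V_{a,b}$, $\mathsf S_{a,b}$, if \eqref{lat} is dispersive.
\end{enumerate}
Conversely, every non-zero flow of these hierarchies is admissible.
\end{thm}

\subsection{The dispersion laws of the Lax hierarchies}
Both series are attached to the polynomial
\begin{equation}\label{tetra}
P(Z)=Z^n+\tau Z^b+c\,\tau^{-1}Z^a+1
\end{equation}
with spectral parameter $\tau$. We put
\begin{equation}\label{defB}
c=0,\ \ B=w^a\tau^n\ \text{ for }\mathsf V_{a,b};\qquad
c=w^{-2},\ \ B=w^n(\tau^n+c^n\tau^{-n})\ \text{ for }\mathsf S_{a,b}.
\end{equation}
As $\tau\to\infty$, the polynomial $P$ has $a$ large roots of order $\tau^{1/a}$ and $b$ small roots of order $\tau^{-1/b}$.

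\begin{lem}\label{models}
The dispersion law $\Om_p$ of the flow $\p/\p t_p$ of $\mathsf V_{a,b}$ or $\mathsf S_{a,b}$ is odd. If $q$ is the ratio of a large root of $P$ to a small one, then $\Om_p(q)=Q_p(B)+O(1)$ as $\tau\to\infty$, where $Q_p$ is a polynomial of degree $p$ with constant coefficients. Moreover, the last assertion of Theorem \ref{main} holds.
\end{lem}

\begin{proof}
Write the flow as $L_t=[A,L]$. For constant $w$ the operators commute, which gives (C1). Let $\lambda(z)$ and $A(z)$ be their symbols. Perturb $w$ by $q^j$ at the site $j$. The variation of $L$ sends $z^j$ to $\ell\cdot(qz)^j$, where $\ell=z^{-b}$ for $\mathsf V_{a,b}$ and $\ell=(z^n-\lambda(z))/((qz)^b+w)$ for $\mathsf S_{a,b}$. The linearized Lax equation reads
\[
\Om_p(q)\,\ell=\big(A(qz)-A(z)\big)\ell+\big(\lambda(z)-\lambda(qz)\big)\ell_A
\]
with a Laurent polynomial $\ell_A$. Hence $\Om_p(z_1/z_2)=A(z_1)-A(z_2)$ for any two distinct roots of $\lambda(z)=\lambda$ with generic $\lambda$. In particular $\Om_p$ is odd.

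Let $\lambda\to\infty$. Then $a$ roots tend to infinity, and at them $A$ equals $\lambda^{pn}+O(1)$, respectively $\lambda^{pb}+O(1)$. At the other $b$ roots $A$ stays bounded. The substitution $z=w^{1/n}Z$, respectively $z=(-\lambda)^{1/n}Z$, turns $\lambda(z)=\lambda$ into $P(Z)=0$, with $w^a\tau^n=(-\lambda)^n$, respectively $w^n\tau^n=(-\lambda)^b$. This proves the second assertion, and with it (C3).

For $\mathsf V_{a,b}$ we have $\Om_p'(1)=pab\binom{pn}{pa}w^{pa}$. For $\mathsf S_{a,b}$, the odd Laurent polynomial $\pm w^{-pn}\Om_p$ is determined by the expansion of $\tau^{pn}$ in powers of $1/q$, whose coefficients are polynomials in $c$. So it tends, as $w\to\infty$, to the dispersion law of $\mathsf V_{a,b}$ at $w=1$, up to sign. Thus $\Om_p'(1)$ grows exactly like $w^{pn}$, and (C2) holds for every non-zero flow of either hierarchy. The case of $\mathsf B$ is immediate.
\end{proof}

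\begin{rmk}
Since $\Om_p$ has degree $pab$, only the hierarchies with $dab\le m$ can occur for an equation \eqref{lat} of order $m$. For $m=2$ these are $\mathsf V_{1,1}$, its dilation by $2$, $\mathsf V_{1,2}$ and $\mathsf S_{1,2}$. For example, the lattice
\[
u_t=(u^2+1)\Big(u_2\sqrt{u_1^2+1}-u_{-2}\sqrt{u_{-1}^2+1}\Big)
\]
has, for $w=\sqrt{u^2+1}$, the dispersion law of the first flow $w_t=w^2(w_2w_1-w_{-1}w_{-2})-w(w_1-w_{-1})$ of $\mathsf S_{1,2}$.
\end{rmk}

\section{The interaction of linear waves}

From now on \eqref{lat} is admissible. We work over an algebraic closure $\bbF$ of the field of meromorphic functions on $U$. The derivation $\p_u$ extends to $\bbF$, and its field of constants is $\bbC$.

\subsection{Multi-wave solutions}
The \emph{symbols} of a lattice flow $g$ are
\[
\hat g_r(z_1,\dots,z_r)=\sum\frac{\p^rg}{\p u_{j_1}\cdots\p u_{j_r}}(u,\dots,u)\,z_1^{j_1}\cdots z_r^{j_r}.
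\]
They satisfy
\begin{equation}\label{du}
\hat g_{r+1}(z_1,\dots,z_r,1)=\p_u\hat g_r(z_1,\dots,z_r).
\end{equation}
If $g$ is a symmetry, then linearizing $[f,g]=0$ at a constant gives $g(u,\dots,u)\,\p_u\om=0$. So $g$ satisfies (C1). Denote by $V$ the space of the dispersion laws $\Om=\hat g_1$ of all symmetries.

For a finite set $S$ of indices put $z_S=\prod_{i\in S}z_i$ and $G^\Om(S)=\sum_{i\in S}\Om(z_i)-\Om(z_S)$. If $\Om\ne0$ and $|S|\ge2$, then $G^\Om(S)\ne0$. Define symmetric rational functions $\Phi(S)$ of the $z_i$, $i\in S$, by $\Phi(\{i\})=1$ and
\begin{equation}\label{rec}
G^\Om(S)\,\Phi(S)=\sum_{r\ge2}\ \sum_{S=S_1\sqcup\dots\sqcup S_r}\hat g_r(z_{S_1},\dots,z_{S_r})\,\Phi(S_1)\cdots\Phi(S_r),
\end{equation}
taken for $g=f$ and $\Om=\om$. The inner sum is over unordered partitions. When $|S|=r$ we also write $\Phi_r$ and $G_r^\Om$. Let $j$ be the lattice site, $E_i=\eta_iz_i^je^{\om(z_i)t}$ with $\eta_i^2=0$, and $E_S=\prod_{i\in S}E_i$. Then \eqref{rec} says that
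\[
\mathbf u=u+\sum_{S\ne\emptyset}\Phi(S)E_S
\]
solves \eqref{lat}.

\begin{lem}\label{lin}
If $\sum_{S\ne\emptyset}W(S)E_S$ solves the linearization of \eqref{lat} at $\mathbf u$, then $W(S)=\Phi(S)\sum_{i\in S}W(\{i\})$. The relation \eqref{rec} holds for every symmetry $g$, and $g$ is determined by $\Om$.
\end{lem}

\begin{proof}
The series $\sum_iW(\{i\})\,\eta_i\,\p\mathbf u/\p\eta_i$ is a solution with the same terms of first order. These terms determine all others, because $G^\om(S)\ne0$ for $|S|\ge2$. Applying this to the solution $g(\mathbf u)$ gives \eqref{rec}, and \eqref{rec} expresses the $\hat g_r$ recursively through $\Om$.
\end{proof}

By \eqref{du} and \eqref{rec},
\[
\Phi_2(z,e^\delta)=\frac{\kappa(z)}{\delta}+\gamma(z)+O(\delta),\qquad \kappa=\frac{\p_u\om}{\sigma-\om'}\ne0,
\]
with some $\gamma\in\bbF(z)$, and
\begin{equation}\label{loew}
\nabla\Om=\Om'(1)\,\kappa\quad\text{for all }\Om\in V,\qquad \nabla=\p_u+\kappa(z)\,z\p_z .
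\end{equation}
The function $\kappa$ is bounded at $z=0$ and $z=\infty$. The operator $\Om\mapsto\nabla\Om-\Om'(1)\kappa$ obeys the Leibniz rule over $\bbF$. Hence elements of $V$ that are independent over $\bbC$ are independent over $\bbF$, and \emph{the degrees of the elements of $V$ are unbounded}.

Let $d$ be the largest integer with $V\subset\cO[z^d,z^{-d}]$, and let $\mu_d$ be the group of $d$-th roots of unity. Then $\kappa$ is $\mu_d$-invariant. On functions of several variables we let $\nabla$ act as $\p_u+\sum_i\kappa(z_i)z_i\p_{z_i}$.

\begin{lem}\label{soft}
For $S\ne\emptyset$ we have
\[
\Phi(e^\delta,S)=\frac1\delta\sum_{i\in S}\kappa(z_i)\,\Phi(S)+\Big(\nabla+\sum_{i\in S}\gamma(z_i)\Big)\Phi(S)+O(\delta).
\]
\end{lem}

\begin{proof}
For $|S|\ge2$ the function $G^\om(e^\delta,S)$ does not vanish at $\delta=0$. So the pole is at most simple, by induction. The series $e^{\delta j+\om(e^\delta)t}\sum_S\Phi(e^\delta,S)E_S$ solves the linearized equation, and so do its Laurent coefficients $W_{-1},W_0$. Lemma \ref{lin} applied to $W_{-1}$ gives the first term. Next,
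\[
W_0=(j+\sigma t)W_{-1}+1+\sum_{S\ne\emptyset}\Phi^{(0)}(S)E_S,
\]
where $\Phi^{(0)}(S)$ is the coefficient of $\delta^0$. By \eqref{loew} we have $\nabla E_i=(j+\sigma t)\kappa(z_i)E_i$. So the solution $\nabla\mathbf u$ of the linearized equation has the same form as $W_0$, with $\nabla\Phi(S)$ in place of $\Phi^{(0)}(S)$. It remains to apply Lemma \ref{lin} to $W_0-\nabla\mathbf u$.
\end{proof}

\subsection{The poles of the interaction coefficients}
Divisors below are irreducible divisors of the torus $(\bbF^*)^r$.

\begin{lem}\label{poles}
Let $r\ge3$, and let $D$ be a divisor on which $G_r^\Om$ vanishes for all $\Om\in V$. Then $r=3$, $D=\{z_iz_j=\zeta\}$ with $\zeta\in\mu_d$, and all $\Om\in V$ are odd. Consequently, every polar divisor of any $\Phi_r$ is either pulled back from a polar curve of $\Phi_2$, or has the form $z_iz_j=\zeta$ with $\zeta\in\mu_d$. The second case occurs only if all $\Om\in V$ are odd.
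\end{lem}

\begin{proof}
Consider $z_1,\dots,z_r$ and $z_0=z_1\cdots z_r$ as functions on $D$. We claim that each non-constant $z_i$ is algebraically dependent on another non-constant $z_j$. Suppose this fails for $z_i$. We use Abel's elimination. Our hypothesis is a relation $\sum_j\mathcal L_j\Om(z_j)=0$, valid for all $\Om\in V$, where $\mathcal L_j$ is a differential operator in $z_j$ with coefficients in $\bbF(D)$, and $\mathcal L_i\ne0$. If $\mathcal L_j\ne0$ for some $j\ne i$, divide by its leading coefficient and apply an $\bbF$-derivation of $\bbF(D)$ that kills $z_j$ but not $z_i$. This lowers the order of $\mathcal L_j$, or removes it. It keeps $\mathcal L_i$ non-zero and does not revive operators that are already zero. After finitely many steps all $\Om\in V$ satisfy one non-zero linear differential equation. This is impossible, since they span an infinite dimensional space over $\bbF$.

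Thus the non-constant $z_i$ fall into at most $(r+1)/2$ classes of mutually dependent functions. There are at least $\dim D=r-1$ classes. Hence $r=3$, and there are two independent classes $\{z_i,z_j\}$ and $\{z_l,z_0\}$. The function $z_iz_j=z_0/z_l$ is algebraic over both, so it is a constant $\zeta$. On $D$ we now have
\[
\Om(z_i)+\Om(\zeta/z_i)=\Om(\zeta z_l)-\Om(z_l).
\]
Both sides are constant, and the right-hand side has no constant term. So both vanish, which means that $\zeta\in\mu_d$ and that $\Om$ is odd. The assertion about $\Phi_r$ follows from \eqref{rec} by induction.
\end{proof}

On a polar curve of $\Phi_2(x,y)$ we have $\Om(xy)=\Om(x)+\Om(y)$ for all $\Om\in V$. If $x$ or $y$ is constant on the curve, then its value lies in $\mu_d$. We call a polar curve a \emph{resonance curve} if none of $x$, $y$, $xy$ is constant on it.

Let $K$ be an algebraically closed extension of $\bbF$ of transcendence degree one, and $\Ko=K\setminus\bbF$. By a valuation we mean a valuation of $K$ that is trivial on $\bbF$. A pair $(x,y)$ of elements of $\Ko$ is a generic point of a unique curve over $\bbF$. We call the pair \emph{resonant} if this is a resonance curve. Each $x$ belongs to finitely many resonant pairs. A function $\varphi$ is \emph{additive} if $\varphi(xy)=\varphi(x)+\varphi(y)$ for all resonant pairs. For $x\in\Ko$, let $D_x$ be the derivation of $K$ that extends $\p_u$ and satisfies $D_xx=\kappa(x)x$. Then $D_x(\varphi(x))=(\nabla\varphi)(x)$ for $\varphi\in\bbF(z)$.

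\begin{lem}\label{reson}
Let $C$ be a resonance curve with generic point $(x,y)$.
\begin{enumerate}[(i)]
\item The pole of $\Phi(x,y,S)$ along $C$ is simple, and
$\res_C\Phi(x,y,S)=\res_C\Phi_2\cdot\Phi(xy,S)$.
\item The function $\kappa$ is additive, and $D_x=D_y=D_{xy}$. In particular, $\nabla$ takes additive rational functions to additive ones.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{grp}
\om'(y)\ne\om'(xy).
\end{equation}
Otherwise, differentiating $G_2^\om=0$ along $C$ gives $\om'(x)=\om'(y)=\om'(xy)$. Take a valuation $v$ at which this function has a pole. Then $v(x)$, $v(y)$, $v(xy)$ are non-zero, and any two of them that have the same sign are equal. But $v(xy)=v(x)+v(y)$ has the sign of one of the summands, so the other summand vanishes. This contradiction proves \eqref{grp}, and shows that $G_2^\om$ has a simple zero along $C$.

For $S\ne\emptyset$ the restriction of $G^\om(x,y,S)$ to $C$ is $G^\om(xy,S)\ne0$. In \eqref{rec} only the partitions that keep $x$ and $y$ in one block contribute to the pole. So the residues satisfy the same recursion as $\Phi(xy,S)$, which proves (i).

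By Lemma \ref{poles}, the only polar divisors of $\Phi_3(z,x,y)$ that contain $\{1\}\times C$ are $z=1$ and $\bbF^*\times C$. The residues along them therefore commute. By Lemma \ref{soft} and (i), this gives $\kappa(x)+\kappa(y)=\kappa(xy)$. Put $e=D_xy/y-\kappa(y)$. Then also $e=D_x(xy)/(xy)-\kappa(xy)$. Applying $D_x$ to $G_2^\om(x,y)=0$ and using \eqref{loew}, we get $e\cdot(\om'(y)-\om'(xy))=0$. So $e=0$.
\end{proof}

\subsection{The long wave limit}
We now expand at $z_i=e^{k_i}=1$.

\begin{lem}\label{dich}
In the viscous case $G_2^\om$ is $k_1k_2$ times a unit of $\bbF[[k_1,k_2]]$, and $\kappa(1)$ is finite and non-zero. In the dispersive case $\om'''(1)\ne0$, and all $\Om\in V$ are odd.
\end{lem}

\begin{proof}
The viscous case is clear, with $\kappa(1)=-\p_u\sigma/\om''(1)$. In the dispersive case write $\om=\sigma k+\om_rk^r+\cdots$ with $r\ge3$ and $\om_r\ne0$. Expand \eqref{lat} at a generic constant $u_*$ in powers of $\tilde u=u-u_*$ and its derivatives, and give $\tilde u^{(i)}$ the weight $r-1+i$. After the term $\sigma(u_*)\tilde u_x$ is removed, the part of lowest weight is
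\[
\tilde u_t=\om_r(u_*)\,\tilde u^{(r)}+\p_u\sigma(u_*)\,\tilde u\tilde u_x .
\]
The parts of lowest weight of the symmetries of \eqref{lat} span an infinite dimensional space of polynomial symmetries of this equation. By the theorem of Sanders and Wang \cite{SW}, a nonlinear homogeneous polynomial equation $u_t=u^{(r)}+\cdots$ with positive weight of $u$ and with infinitely many symmetries belongs to one of ten hierarchies, in which this weight is $\frac12$, $1$ or $2$. Hence $r=3$.

It follows that
\[
\kappa=\frac{\kappa_0}{k}+\cdots,\qquad \kappa_0=-\frac{\p_u\sigma}{3\om_3}\ne0.
\]
By \eqref{rec}, the homogeneous parts of lowest degree of $\Phi_2$ and $\Phi_3$ are
\begin{equation}\label{lowest}
\frac{\kappa_0}{k_1k_2}\qquad\text{and}\qquad
\frac{\kappa_0^2\,(k_1+k_2+k_3)^2}{k_1k_2k_3\,(k_1+k_2)(k_1+k_3)(k_2+k_3)} .
\end{equation}
Besides the two axes, the curve $G_2^\om=0$ has one branch through the origin, which is smooth and tangent to $k_1+k_2=0$. This branch does not lie on a resonance curve: on it $\kappa(z_1z_2)$ would have a pole of higher order than $\kappa(z_1)$ and $\kappa(z_2)$, contrary to the additivity of $\kappa$.

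Suppose that some $\Om\in V$ is not odd. Then $z_1z_2=1$ is not a polar curve of $\Phi_2$ either. By Lemma \ref{poles}, the only polar divisors of $\Phi_3$ through the origin are $k_i=0$. This contradicts \eqref{lowest}.
\end{proof}

\subsection{The phase shift}
In this subsection the lattice is dispersive, so $\kappa$ is odd. If a curve $xy=\zeta$ is polar for $\Phi_2$, then $\Om(x)-\Om(x/\zeta)$ is constant for all $\Om\in V$, so that $\zeta\in\mu_d$. For a resonant pair and any valuation $v$ we have
\begin{equation}\label{ends}
v(x)\,v(y)\,v(xy)=0 .
\end{equation}
Indeed, otherwise one of $|v(x)|$, $|v(y)|$, $|v(xy)|$ exceeds the other two. As $\om$ is odd, one term of $\om(x)+\om(y)-\om(xy)$ would then have a pole of higher order than the others.

\begin{lem}\label{phase}
The function $\Phi_2(\xi,e^\delta/\xi)$ is regular at $\delta=0$, and $\Phi_3(z,\xi,e^\delta/\xi)$ has a simple pole there. Its residue $\theta(z;\xi)=\theta(z;1/\xi)$ has the following properties.
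\begin{enumerate}[(i)]
\item Let $\hat\gamma(\xi)=\gamma(\xi)+\gamma(1/\xi)-\kappa'(\xi)$, and let the prime on $\theta$ refer to $z$. Then
\begin{equation}\label{rauch}
\nabla\theta(z;\xi)+\hat\gamma(\xi)\,\theta(z;\xi)=\theta'(1;\xi)\,\kappa(z).
\end{equation}
\item As a function of $z$, it is odd, $\mu_d$-invariant and additive.
\item There is a power series $\Pi$ with $\Pi(0,0)=-\kappa_0^2$ such that
\begin{equation}\label{local}
\theta(e^k;e^l)=\frac{k\,\Pi(k^2,l^2)}{l^2(k^2-l^2)} .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
For $\Om\in V\setminus\{0\}$, both $G_2^\Om$ and $G_3^\Om=\delta\,(\Om'(\xi)-\Om'(z))+\cdots$ have simple zeros at $\delta=0$. Let $\nu(\xi)$ be the residue of $\Phi_2$. By \eqref{du}, \eqref{rec} and \eqref{loew}, the coefficient of $\delta^{-2}$ in $\Phi_3$ is
\[
\nu(\xi)\,\kappa(z)\,\frac{\Om'(1)-\Om'(z)}{\Om'(\xi)-\Om'(z)} .
\]
It does not depend on $\Om$, while the degree in $\xi$ of the last factor is unbounded on $V$. Hence $\nu=0$, and the pole of $\Phi_3$ is at most simple. By induction the same holds for $\Phi(S,\xi,e^\delta/\xi)$. The residues form a solution of the linearized equation, so Lemma \ref{lin} gives
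\begin{equation}\label{resth}
\res_{\delta=0}\Phi(S,\xi,e^\delta/\xi)=\sum_{i\in S}\theta(z_i;\xi)\,\Phi(S).
\end{equation}

By Lemma \ref{poles}, the product $\delta_0\delta\,\Phi_4(e^{\delta_0},z,\xi,e^\delta/\xi)$ is regular at $\delta_0=\delta=0$ for generic $z$ and $\xi$. We compute the residue of $\Phi_4$ in $\delta$ in two ways, by \eqref{resth} and from Lemma \ref{soft}. The polar parts in $\delta_0$ show that $\theta(z;\xi)$ is regular at $z=1$ and vanishes there. Since $\nabla\delta=\kappa'(\xi)\,\delta+O(\delta^2)$, the coefficients of $\delta_0^0$ give
\[
\theta'(1;\xi)\kappa(z)+\gamma(z)\theta=\nabla\theta-\kappa'(\xi)\theta+\big(\gamma(z)+\gamma(\xi)+\gamma(1/\xi)\big)\theta .
\]
This is \eqref{rauch}. In the same way, the residues of $\Phi_4(x,y,\xi,e^\delta/\xi)$ along $\delta=0$ and along a resonance curve commute, which gives the additivity.

We now know that $\Phi_2=N/(k_1k_2)$ with a symmetric power series $N$. The series $N(k,0)=k\kappa$ is even, so $\p_2N(0,0)=\p_1N(0,0)=0$, and $\gamma=\p_2N(k,0)/k$ is regular at $k=0$. Thus $\hat\gamma(e^l)=\kappa_0l^{-2}+O(1)$. Let $\Delta$ be $\theta(1/z;\xi)+\theta(z;\xi)$, or $\theta(\zeta z;\xi)-\theta(z;\xi)$ with $\zeta\in\mu_d$. Then $(\nabla+\hat\gamma)\Delta=0$. If $\Delta\ne0$, its expansion in $l=\log\xi$ starts with a term $\Delta_j(z)l^j$, where $j$ is even. The equation gives $(j+1)\kappa_0\Delta_j=0$, which is absurd. This proves (ii).

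Finally, $G_3^\om$ is $\prod_{i<j}(k_i+k_j)$ times a unit. So $k_1k_2k_3\prod_{i<j}(k_i+k_j)\,\Phi_3$ is a power series, and (iii) follows from (ii) and \eqref{lowest}.
\end{proof}

\section{The root system of a dispersive lattice}

Throughout this section the lattice is dispersive. We extract a root system from the poles of $\theta$, and then determine it.

\subsection{The Cartan pairing}
By \eqref{local}, the function $\theta(x;\xi)\in K(\xi)$ has a simple pole at $\xi=x$ for each $x\in\Ko$. For $z,x\in\Ko$ we define
\[
\pr zx=2\,\frac{\res_{\xi=x}\theta(z;\xi)\,d\xi}{\res_{\xi=x}\theta(x;\xi)\,d\xi}.
\]
We have $\pr xx=2$. By Lemma \ref{phase}, the function $z\mapsto\pr zx$ is odd, $\mu_d$-invariant and additive.

\begin{lem}\label{strings}
Suppose that $z\notin\mu_dx^{\pm1}$ and $p=\pr zx\ne0$. Then $p\in\{\pm1,\pm2\}$. If we put $y=x$ for $p<0$ and $y=1/x$ for $p>0$, then the pairs $(y,zy^j)$, $0\le j<|p|$, are resonant.
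\end{lem}

\begin{proof}
By Lemma \ref{poles}, one of the pairs $(x^{\pm1},z)$ is resonant. By \eqref{ends}, $z$ is not a constant multiple of a power of $x$. So the same is true for all $z_j=zx^j$, $j\in\bbZ$.

Fix a non-zero $\bbF$-derivation $y\mapsto\dot y$ of $K$, and let $y(t)\in K[[t]]$ be the corresponding Taylor series of $y\in K$. If $y_1,y_2\in\Ko$, then the irreducible equation of the curve through $(y_1,y_2)$, evaluated at $(y_1(t_1),y_2(t_2))$, is $t_1-t_2$ times a unit. Hence, for $y_1y_2\notin\bbF$,
\[
\Phi_2\big(y_1(t_1),y_2(t_2)\big)=\frac{N(y_1,y_2)+O(t_1,t_2)}{t_1-t_2},
\]
where $N(y_1,y_2)\in K$ is non-zero exactly when the pair is resonant.

Consider $\Psi=\Phi_3\big(x(t_1),x^{-1}(t_2),z_j(t_3)\big)$. By Lemmas \ref{poles}, \ref{reson} and \ref{phase}, the product of $\Psi$ with $\prod_{i<i'}(t_i-t_{i'})$ is a power series. By Lemma \ref{reson}(i), the residue of $\Psi$ along $t_2=t_3$ has at most a simple pole at $t_1=t_3$. So this power series vanishes for $t_1=t_2=t_3$, and
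\[
\Psi=\frac{A_1(t)}{(t_1-t_3)(t_2-t_3)}+\frac{A_2(t)}{(t_1-t_2)(t_2-t_3)}
\]
with power series $A_1$, $A_2$. The residues along $t_1=t_3$ and along $t_2=t_3$ give
\[
A_1(0)=N(x,z_j)N(x^{-1},z_{j+1}),\qquad A_1(0)+A_2(0)=N(x^{-1},z_j)N(x,z_{j-1}).
\]
The residue along $t_1=t_2$ gives
\[
A_2(0)=x\dot x^{-2}\res_{\xi=x}\theta(z_j;\xi)\,d\xi=\chi\,\pr{z_j}x,
\]
where $\chi\in K^*$ depends only on $x$.

On a $K$-vector space with basis $\mathbf e_j$, $j\in\bbZ$, define
\[
E\mathbf e_j=N(x,z_j)\,\mathbf e_{j+1},\qquad F\mathbf e_j=\chi^{-1}N(x^{-1},z_j)\,\mathbf e_{j-1},\qquad H\mathbf e_j=\pr{z_j}x\,\mathbf e_j .
\]
We have just shown that $[E,F]=H$. Additivity gives $[H,E]=2E$ and $[H,F]=-2F$. Only finitely many of the $N(x^{\pm1},z_j)$ are non-zero, so $\mathbf e_0$ lies in a finite dimensional representation of $\mathfrak{sl}_2$. Hence its weight $p$ is an integer. Moreover $E^{|p|}\mathbf e_0\ne0$ if $p<0$, and $F^p\mathbf e_0\ne0$ if $p>0$. This yields the resonant pairs. For a valuation with $v(y)\ne0$, \eqref{ends} gives $v(zy^j)\in\{0,-v(y)\}$ for $0\le j<|p|$. So $|p|\le2$.
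\end{proof}

The pairing therefore takes values in $\{0,\pm1,\pm2\}$, and it is invariant under $\Aut(K/\bbF)$. Put $s_xz=z\,x^{-\pr zx}$. Lemma \ref{strings} shows that $s_xz\in\Ko$, and that
\begin{equation}\label{refl}
\varphi(s_xz)=\varphi(z)-\pr zx\,\varphi(x)
\end{equation}
for every odd, $\mu_d$-invariant and additive function $\varphi$. For $z\in\mu_dx^{\pm1}$ both statements are obvious.

\subsection{Finiteness}
We call $z$ and $x$ \emph{adjacent} if $\pr zx\ne0$. This relation is symmetric. Indeed, suppose that $\pr zx=p\ne0$ and $\pr xz=0$, and let $y=s_xz$. By \eqref{refl} we have $\pr yz=2$, $\pr yx=-p$ and $\pr{s_zy}x=-3p$, which is impossible.

Fix a connected component $X$ of the adjacency graph on $\Ko$. It is stable under $\mu_d$, under inversion, and under the $s_x$ with $x\in X$. If $(x,y)$ is resonant, then $x$, $y$, $xy$ lie in one component, because $\pr x{z}+\pr y{z}=\pr{xy}z$ for $z=x,y,xy$. The group $\Aut(K/\bbF)$ acts transitively on $\Ko$, so the stabilizer $\Gamma$ of $X$ acts transitively on $X$.

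\begin{prop}\label{rootsys}
The set $X$ is finite. The map $\wt(z)=(\pr zx)_{x\in X}\in\bbQ^X$ identifies $X/\mu_d$ with an irreducible simply laced root system $R$. For $\wt(z)=\alpha$ put $q_\alpha=z^d$. Then $\alpha\mapsto q_\alpha$ extends to a homomorphism from the root lattice to $K^*$, and $\alpha\mapsto\Om(z)$ extends to a linear function for every $\Om\in V$.
\end{prop}

\begin{proof}
By Lemma \ref{strings}, each vertex has finitely many neighbours. If $x_0,x_1,x_2,x_3$ were a shortest path, then by \eqref{refl} the vertex $s_{x_1}x_2$ would be adjacent to both $x_0$ and $x_3$. So $X$ has diameter at most two, and it is finite.

By \eqref{refl}, $\wt(s_xz)=\wt(z)-\pr zx\wt(x)$. Hence $R=\wt(X)$ is a root system in its span, the coroot of $\wt(x)$ being the $x$-th coordinate \cite[Ch.\,VI]{Bou}. It is irreducible because $X$ is connected, and reduced because the pairing is at most $2$. It is simply laced because $\Gamma$ acts on it transitively by automorphisms.

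Suppose that $\wt(z)=\wt(x)$ and $z\notin\mu_dx$. Then $\pr zx=2$, so the pair $(1/x,z)$ is resonant. By additivity $\wt(z/x)=0$, although $z/x\in X$. This is impossible. The last assertions follow from the definition of $s_x$ and from \eqref{refl}, since all roots are obtained from the simple ones by simple reflections.
\end{proof}

\subsection{The spectral curve}

\begin{thm}\label{curve}
The root system $R$ is of type $A_{n-1}$. There are coprime integers $a\le b$ with $a+b=n$, and elements $\tau\in\Ko$ and $c\in\bbF\setminus\{1\}$, with $c=0$ if $n=2$, such that the $q_\alpha$ are the ratios $Z_i/Z_j$, $i\ne j$, of the roots of \eqref{tetra}. These ratios are all the solutions of an equation
\[
\beta(q)=\tau^n+c^n\tau^{-n},\qquad \beta\in\bbF(q).
\]
Every $\Om\in V$, written as a function of $q=z^d$, has the form $Q(\beta(q))+O(1)$ as $q\to\infty$, where $Q$ is a polynomial over $\bbF$.
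\end{thm}

\begin{proof}
\emph{Step 1: the fixed field.} The group $\Gamma$ contains $\Aut(K/\bbF(q_\alpha))$. So its fixed field lies in $\bbF(q_\alpha)$, and it contains the symmetric functions of the $q_\alpha$. By L\"uroth's theorem it equals $\bbF(\beta)$, where $\beta=\beta(q_\alpha)$ for a rational function $\beta(q)$ with $\beta(\infty)=\infty$. Since $\Gamma$ is transitive, this function does not depend on $\alpha$, and the $q_\alpha$ are all the roots of $\beta(q)=\beta$. In particular $\beta(1/q)=\beta(q)$ and $\Gamma=\Aut(K/\bbF(\beta))$. The $q_\alpha$ are integral over $\bbF[\beta]$. Hence \emph{a $\Gamma$-invariant element that is integral over $\bbF[q_\alpha:\alpha\in R]$ is a polynomial in $\beta$.}

Embed $K$ into the field of Puiseux series in $1/\beta$, and write $\deg$ for the degree in $\beta$. The monodromy $\beta^{1/j}\mapsto e^{2\pi i/j}\beta^{1/j}$ defines an element $T\in\Gamma$ that preserves degrees. Let $N$ be the order of the pole of $\beta(q)$ at infinity. Exactly $N$ of the $q_\alpha$ have positive degree. This degree is $1/N$, and $T$ permutes them cyclically. Thus $\varpi(\alpha)=N\deg q_\alpha$ is a non-zero linear function with values $0,\pm1$ on $R$, that is, a minuscule coweight. The $N$ roots with $\varpi(\alpha)=1$ form one $T$-orbit.

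\emph{Step 2: the types $D$ and $E$ do not occur.} We use the tables of \cite{Bou}. The system $E_8$ has no minuscule coweight. For $E_6$ and $E_7$ we have $N=16$ and $N=27$. But $GL_6(\bbZ)$ has no element of finite order divisible by $16$, and $GL_7(\bbZ)$ has none of finite order divisible by $27$.

Let $R=D_n=\{\pm\mathbf e_i\pm\mathbf e_j\}$ with $n\ge4$. Up to $\Aut R$, either $\varpi$ is the first coordinate, or $n\ge5$ and $\varpi$ is half the sum of the coordinates. In the first case $N=2n-2$. The sum of the $q_\lambda$ over the $\Aut R$-orbit of $2\mathbf e_1$ is $\Gamma$-invariant and has degree $2/N$, because $2\mathbf e_1$ is the only vector of the orbit with $\varpi=2$. It cannot be a polynomial in $\beta$. In the second case $T$ permutes the $\mathbf e_i$, and it acts transitively on the roots $\mathbf e_i+\mathbf e_j$. So it is an $n$-cycle and $\binom n2\le n$, which is false.

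\emph{Step 3: the type $A_{n-1}$.} For $n=2$ take $Z_{1,2}=q_\alpha^{\pm1/2}$ and $\tau=-Z_1-Z_2$. Let $n\ge3$. Choose $y_1,\dots,y_n\in K$ with product $1$ and $q_{\mathbf e_i-\mathbf e_j}=y_i/y_j$. They are integral over $\bbF[\beta]$, since $y_i^n=\prod_jy_i/y_j$. We may assume that $\varpi$ is the $a$-th fundamental coweight with $a\le b=n-a$. Then $N=ab$. Moreover $a$ of the $y_i$ have degree $1/(an)$, and the other $b$ have degree $-1/(bn)$. Their elementary symmetric functions therefore satisfy
\[
\deg e_a=1/n,\qquad \deg e_j<1/n\quad(j\ne a).
\]

An element of $\Gamma$ permutes the $y_i$, multiplies them by a common $n$-th root of unity, and possibly inverts all of them. The inversion exchanges $e_j$ and $e_{n-j}$. Hence $e_je_{n-j}$ and $e_j^n+e_{n-j}^n$ are polynomials in $\beta$. The first has degree at most $2/n<1$, so it is constant. Taking $j=a$, we see that $a\ne b$ and that $c=e_ae_b$ belongs to $\bbF$. For $j\ne a,b$ the second has degree less than $1$, so $e_j\in\bbF$.

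Since $T$ preserves degrees and $a\ne b$, it involves no inversion. So $Te_j=\zeta^je_j$ for some $n$-th root of unity $\zeta$. The leading term of $e_a$ is a multiple of $\beta^{1/n}$, whence $\zeta^a=e^{2\pi i/n}$. Thus $\gcd(a,n)=1$ and $\zeta$ is primitive. This forces the constants $e_j$ with $0<j<n$, $j\ne a,b$, to vanish. So the $Z_i=-y_i$ are the roots of \eqref{tetra} with $\tau=e_a$. The polynomial $e_a^n+e_b^n$ in $\beta$ has degree one, and we take it as the new $\beta$. If $c=1$, then $P=(Z^a+\tau)(Z^b+\tau^{-1})$ and some $q_\alpha$ is constant, which is not the case.

\emph{Step 4: the polar parts.} If $\varpi(\alpha)=\varpi(\tilde\alpha)=1$, then $\alpha-\tilde\alpha$ is a sum of roots on which $\varpi$ vanishes. By Proposition \ref{rootsys}, the degree of $\Om(q_\alpha)-\Om(q_{\tilde\alpha})$ is not positive. Taking $\tilde\alpha=T\alpha$, we see that the terms of positive degree in the Puiseux series $\Om(q_\alpha)$ are $T$-invariant. They are thus integer powers of $\beta$.
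\end{proof}

\section{The dispersion laws}

In this section we find how the dispersion laws depend on $u$. We use the following observation: if $\kappa$ has a pole at $z_0\in\bbF^*$, then a polar curve of $\Phi_2(x,y)$ other than $y=1$ passes through $(z_0,1)$.

\subsection{The viscous case}

\begin{prop}\label{visc}
For a viscous lattice there is a non-constant $w\in\cO$ such that every $\Om\in V$ is a linear combination, over $\bbC$, of the $w^p(z^p-1)$.
\end{prop}

\begin{proof}
Suppose that $\kappa$ has a pole of order $j\ge1$ at $z_0\in\bbF^*$, and take a polar curve through $(z_0,1)$ as above. It is not $x=z_0$, because $\kappa$ is regular on $\mu_d$.

Suppose it is $xy=z_0$. Put $e=\p_uz_0/z_0-\kappa(x)-\kappa(y)$. Applying $D_x$ to $\Om(x)+\Om(y)=\Om(z_0)$ gives $e\cdot(\Om'(y)-\Om'(1))\in\bbF$ for all $\Om\in V$. Hence $e=0$. But then $\kappa$ is regular at $z_0$, since it is regular at $1$.

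So it is a resonance curve. Take a valuation $v$ at which $x\to z_0$ and $y\to1$. The additive functions $\kappa$ and $\nabla\kappa$ are regular at $1$, and they have poles of orders $j$ and $2j+1$ at $z_0$. Thus $\kappa(xy)-\kappa(x)$ and $(\nabla\kappa)(xy)-(\nabla\kappa)(x)$ are regular at $v$. As $j$ and $2j+1$ are coprime, it follows that $(xy-z_0)/(x-z_0)\to1$. The valuations of these two differences are therefore
\[
v(y-1)-(j+1)\,v(x-z_0)\qquad\text{and}\qquad v(y-1)-(2j+2)\,v(x-z_0).
\]
The first is zero, because $\kappa(1)\ne0$. So the second is negative, a contradiction.

Hence $\kappa$ has no poles on the projective line, and it does not depend on $z$. Let $\p_uw=-\kappa w$ with $w\ne0$. By \eqref{loew}, for $p\ne0$ the coefficient of $z^p$ in $\Om$ is a constant multiple of $w^p$. Since $\Om(1)=0$, the assertion follows.
\end{proof}

\subsection{The dispersive case}

\begin{prop}\label{disp}
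For a dispersive lattice there is a non-constant $w\in\cO$ such that every $\Om\in V$ is a linear combination, over $\bbC$, of the $\Om_p(z^d)$. Here the $\Om_p$ are the dispersion laws of $\mathsf V_{a,b}$ if $c=0$, and those of $\mathsf S_{a,b}$ if $c\ne0$.
\end{prop}

\begin{proof}
We regard $\kappa$ and the elements of $V$ as functions of $q=z^d$. Put $\hat\beta=\beta$ if $c=0$, and $\hat\beta=c^{-n/2}\beta$ if $c\ne0$.

By Lemmas \ref{reson} and \ref{strings}, the derivation $D_x$ is the same for all $x\in X$. So $(\nabla\hat\beta)(q_\alpha)$ does not depend on $\alpha$, and it is $\Gamma$-invariant. Thus $\nabla\hat\beta=h(\hat\beta)$ with a rational function $h$ over $\bbF$.

On a resonance curve $\beta(x^d)=\beta(y^d)$. The other polar curves meet $y=1$ only at points with $x^d=1$. Hence all poles of $\kappa$ lie in the fibre of $\hat\beta$ through $q=1$, and $h$ has no finite pole except possibly at $\hat\beta(1)$. If this value is finite, then $\kappa\hat\beta'$ is regular at $q=1$, because $\hat\beta$ is even and the pole of $\kappa$ is simple. So $h$ is a polynomial. Its degree is at most one, since $\kappa$ is bounded at infinity.

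We look for zeros of $h$. Let $\beta_0\in\bbC$, and let $q_0\in\bbF^*$ be a zero of $\hat\beta-\beta_0$ of multiplicity $M\ge2$. Then $\p_u\hat\beta$ vanishes at $q_0$. So does $\kappa\hat\beta'$, provided that
\begin{equation}\label{good}
\hat\beta(1)\ne\beta_0,\qquad\text{or}\qquad q_0=1\ \text{ and }\ M\ge3 .
\end{equation}
In these cases $h(\beta_0)=0$. The multiplicity $M$ is the number of pairs $i\ne j$ with $Z_i/Z_j=q_0$, where the $Z_i$ are the roots of \eqref{tetra} at a value of $\tau$ lying over $\beta_0$.

\emph{The case $c=0$.} Over $\beta_0=0$ we have $P=Z^n+1$. Its roots are simple, and a primitive $n$-th root of unity occurs $n$ times as their ratio. So $h(0)=0$ and $\nabla\beta=h_1\beta$. Here $h_1\ne0$, since $\beta$ has constant coefficients and $\kappa\ne0$. Choose $w\ne0$ with $a\,\p_uw=-h_1w$. Then $B=w^a\beta$ satisfies $\nabla B=0$.

\emph{The case $c\ne0$.} Put $w=c^{-1/2}$ and $\eta=w\tau$. Then
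\[
B=\hat\beta=\eta^n+\eta^{-n},\qquad P=Z^n+w^{-1}(\eta Z^b+\eta^{-1}Z^a)+1 .
\]
Over $\beta_0=\pm2$ we have $\eta^{2n}=1$. Take $\zeta$ with $\zeta^n=1$ and $\zeta^a=\eta^2$. Then
\begin{equation}\label{pal}
Z^nP(\zeta/Z)=P(Z).
\end{equation}
Suppose first that $P$ has simple roots, so that $\hat\beta(1)\ne\beta_0$. Since $n\ge3$, there are distinct roots $Z_i$, $Z_j$ with $Z_iZ_j\ne\zeta$. The pairs $(Z_i,Z_j)$ and $(\zeta/Z_j,\zeta/Z_i)$ are different and have the same ratio. So $M\ge2$ for this ratio.

Suppose next that $P$ has a multiple root. Then $q_0=1$ has $M\ge4$, unless there is only one multiple root $Z_0$ and it is double. In that event $Z_0^2=\zeta$ by \eqref{pal}, and the quadratic terms of \eqref{pal} at $Z_0$ give $Z_0^n=1$. The numbers $\eta Z_0^b$ and $\eta^{-1}Z_0^a$ then have product $1$, and the second has square $1$. So $0=P(Z_0)=2\pm2w^{-1}$, contrary to $c\ne1$.

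Thus \eqref{good} can be met over both $2$ and $-2$. Hence $h=0$, that is, $\nabla B=0$. The function $w$ is not constant, since otherwise $\p_uB=0$ and $\kappa=0$.

In both cases $w$ is holomorphic on a smaller disc, and $B$ is the function \eqref{defB}. Let $\Om\in V$. By Theorem \ref{curve}, $\Om=Q(B)+O(1)$ at $q=\infty$, where we may take $Q(0)=0$. By \eqref{loew}, $\nabla\Om$ is bounded there. Since $\nabla B=0$, the coefficients of $Q$ are constants. By Lemma \ref{models}, the difference between $\Om$ and a suitable linear combination of the $\Om_p$ is bounded at infinity. It is an odd Laurent polynomial, so it vanishes.
\end{proof}

\section{The Miura-type transformation}

It remains to show that the dispersion laws determine the hierarchy.

A series $\sum_i\ve^iM^{[i]}$ of differential polynomials has symbols $\hat M_r\in\cO[[k_1,\dots,k_r]]$. They are defined as before: one sets $\ve=1$, differentiates with respect to the jet variables $u^{(i)}$ at a constant, and uses $k^i$ in place of $z^j$. For a lattice flow the two definitions agree under $z=e^k$. The relations \eqref{du}, \eqref{rec} and \eqref{loew} hold for commuting formal flows as well, with the same proofs.

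Let $M=u+O(\ve)$ be a Miura-type transformation with $\hat M_1=\rho(k)$. It preserves the dispersion laws. Evaluating it on $\mathbf u$, we see that the transformed flows have the coefficients $\Phi^M$ given by
\begin{equation}\label{transf}
\Phi^M(S)\prod_{i\in S}\rho(k_i)=\sum_{r\ge1}\ \sum_{S=S_1\sqcup\dots\sqcup S_r}\hat M_r(k_{S_1},\dots,k_{S_r})\,\Phi(S_1)\cdots\Phi(S_r),
\end{equation}
where $k_S=\sum_{i\in S}k_i$.

\begin{prop}\label{rigid}
Let $f$ and $\tilde f$ be admissible lattices with the same dispersion law, and suppose that $V\subset\tilde V$. Then, over a smaller disc, some Miura-type transformation takes every symmetry of $f$ to the symmetry of $\tilde f$ with the same dispersion law.
\end{prop}

\begin{proof}
Choose the disc so that $\p_u\sigma$ has no zeros, and neither has $\om''(1)$ in the viscous case or $\om'''(1)$ in the dispersive case. The two lattices have the same $\kappa$. By \eqref{rec} it suffices to achieve $\Phi_r^M=\tilde\Phi_r$ for all $r$. In this proof all functions are written in the variables $k_i$. In both cases $k_1k_2\Phi_2$ and $k_1k_2\tilde\Phi_2$ belong to $\cO[[k_1,k_2]]$.

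\emph{Step 1: matching $\gamma$.} In the dispersive case $\tilde\gamma-\gamma\in\cO[[k]]$, as we saw in the proof of Lemma \ref{phase}. Also $\nabla$ maps $k^2\cO[[k]]$ bijectively onto $\cO[[k]]$.

In the viscous case $\nabla$ maps $k^2\cO[[k]]$ bijectively onto $k\cO[[k]]$, and the symmetry of $\Phi_2$ gives $\gamma=\kappa(0)/k+\gamma_0+O(k)$. By Lemma \ref{poles}, $\delta_1\delta_2\Phi_3(\delta_1,\delta_2,k)$ is regular at $\delta_1=\delta_2=0$ for generic $k$. So the coefficients of $\delta_1^{-1}\delta_2^0$ and of $\delta_1^0\delta_2^{-1}$ in $\Phi_3$ are equal. Computing them by Lemma \ref{soft}, we find
\[
\nabla\kappa=\big(2\kappa'(0)-\gamma_0\big)\kappa .
\]
So $\gamma_0$ is determined by $\kappa$, and $\tilde\gamma-\gamma\in k\cO[[k]]$.

In either case there is $\rho=1+\sum_{i\ge2}\rho_ik^i$ with $\nabla\log\rho=\tilde\gamma-\gamma$. Take $M=u+\sum_i\ve^i\rho_iu^{(i)}$. By \eqref{transf}, it does not change $\kappa$, and $\gamma^M=\gamma+\nabla\log\rho=\tilde\gamma$. By symmetry,
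\begin{equation}\label{two}
\Phi_2^M-\tilde\Phi_2\in k_1k_2\,\cO[[k_1,k_2]].
\end{equation}

\emph{Step 2: matching $\theta$ in the dispersive case.} By \eqref{transf}, $\theta^M=\theta/(\rho(l)\rho(-l))$. So $\theta^M$ has the form \eqref{local}, and it satisfies the same equation \eqref{rauch} as $\tilde\theta$. Suppose that $\theta^M\ne\tilde\theta$. Let $\Pi=\sum_j\pi_jX^{N-j}Y^j$, with $X=k^2$ and $Y=l^2$, be the lowest homogeneous part of the difference of the two series in \eqref{local}. Here $N\ge1$, since both series start with $-\kappa_0^2$. The lowest part of \eqref{rauch} reads
\[
2(\p_X+\p_Y)\Pi+\Big(\frac1X-\frac1Y\Big)\big(\Pi(X,Y)-\Pi(0,Y)\big)=0 .
\]
Let $j$ be the least index with $\pi_j\ne0$. The coefficient of $X^{N-j}Y^{j-1}$ on the left is $(2j-1)\pi_j$ if $j<N$, and $2N\pi_N$ if $j=N$. Neither vanishes. Hence $\theta^M=\tilde\theta$.

\emph{Step 3: induction.} Let $r\ge2$, and suppose that $\Phi^M_s=\tilde\Phi_s$ for $s<r$. We claim that
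\[
\Delta=\frac{\Phi_r^M-\tilde\Phi_r}{k_1\cdots k_r}\in\cO[[k_1,\dots,k_r]] .
\]
For $r=2$ this is \eqref{two}. Let $r\ge3$. By \eqref{rec}, corresponding symmetries have the same symbols of orders less than $r$. By \eqref{du}, the difference of their $r$-th symbols is divisible by $k_1\cdots k_r$. So \eqref{rec} gives
\[
G_r^\Om\,\Delta\in\cO[[k_1,\dots,k_r]]\qquad\text{for all }\Om\in V.
\]
If $r=3$ and the lattices are dispersive, then $G_3^\om$ is $\prod_{i<j}(k_i+k_j)$ times a unit. The residues of $\Delta$ along these planes vanish by Step 2, and the claim follows.

In all other cases the $G_r^\Om$ have no common factor, by Lemma \ref{poles}. So two of their $\bbF$-linear combinations are coprime Laurent polynomials. By flatness of the completion they remain coprime in the factorial ring $\bbF[[k_1,\dots,k_r]]$, and hence $\Delta$ belongs to this ring. The lowest homogeneous part of $G_r^\om$ is a unit of $\cO$ times a polynomial over $\bbC$. By induction on the degree, the coefficients of $\Delta$ therefore lie in $\cO$.

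The symmetric series $k_1\cdots k_r\Delta$ is the $r$-th symbol of a series $M_{(r)}$ that is homogeneous of degree $r$ in $u_x,u_{xx},\dots$. The lower symbols of $M_{(r)}$ vanish. We compose $M$ with $u\mapsto u-M_{(r)}$. By \eqref{transf}, this achieves $\Phi_r^M=\tilde\Phi_r$ and does not change $\Phi^M_s$ for $s<r$. For $r=2$ it does not change $\theta^M$ either, because $\Phi_2^M$ is regular along $k_1+k_2=0$. Since $M_{(r)}=O(\ve^r)$, the infinite composition converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $w$ from Proposition \ref{visc} or \ref{disp}, and shrink the disc so that $w$ and $\p_uw$ have no zeros. Write the corresponding hierarchy, dilated by $d$ in the dispersive case, in the coordinate $u$. It contains a flow $\tilde f$ with the dispersion law $\om$, and every $\Om\in V$ is the dispersion law of one of its flows. Proposition \ref{rigid} now gives the required transformation. The converse was proved in Lemma \ref{models}.
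\end{proof}

\section{Lattices in Hodge hierarchies and topological deformations}

We return to the hierarchies mentioned in the Introduction. The function $\kappa$ is common to commuting flows, and it is unchanged by the transformations $u+O(\ve)$. In this section we also allow $\ve$ to be rescaled by a constant.

\begin{cor}
Suppose that an admissible lattice is equivalent to a flow that commutes with a Hodge hierarchy of \cite{DLYZ}. Then it is equivalent to a flow of a dilation of some $\mathsf V_{a,b}$, that is, of a fractional Volterra hierarchy with rational parameters.
\end{cor}

\begin{proof}
We take the unknown function of the Hodge hierarchy as the coordinate $u$. By the string equation, the first flow is $u_t=uu_x+\frac{\ve^2}{12}u_{xxx}+\cdots$, where only the first term involves the undifferentiated $u$ \cite{DLYZ}. So $\kappa$ has a pole at $k=0$, and $\p_u\kappa=0$. Thus the lattice is dispersive. Its resonance curves are components of the curve $\kappa(x)+\kappa(y)=\kappa(xy)$, so they are defined over $\bbC$. By Lemma \ref{strings}, all the $q_\alpha$, and hence $c$, are algebraic over the field generated over $\bbC$ by one of them. Since $q_\alpha$ is transcendental over $\bbF$, we get $c\in\bbC$. By the proof of Proposition \ref{disp}, $c$ is non-constant unless it is zero.
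\end{proof}

A one-dimensional generalized Frobenius manifold of charge $\varrho$ has the metric $u^{-\varrho}du^2$ in the canonical coordinate, up to a constant factor. It is the Legendre transform of the trivial Frobenius manifold along $u^{-\varrho/2}\p_u$. By the main theorem of \cite{LQZ2}, its topological deformation is a linear reciprocal transform of the Legendre-extended KdV hierarchy. The new spatial variable is the time of the flow with velocity $A=u^{-\varrho/2}$.

\begin{cor}
Suppose that a flow of the topological deformation of a one-dimensional generalized Frobenius manifold is equivalent to an admissible lattice. Then the charge is $1$, so that the potential is $v^4/12$ up to scaling. The lattice is equivalent to a flow of a dilation of the Volterra hierarchy.
\end{cor}

\begin{proof}
For the KdV hierarchy, with wave number $l$, we have $\nabla=\p_u+Y\p_l$. Here $Y=\kappa_0/l$, and $\kappa_0$ is a non-zero constant. The reciprocal transformation keeps the frequencies of the linear waves. It replaces $l$ by the frequency $k=\Om_A(l)$ of the flow with velocity $A$. By \eqref{loew}, the vector field $\nabla$ is unchanged, and the new function $\kappa$ is $\nabla k=AY$. Hence the lattice is dispersive, and $Y=\kappa/A$ is a rational function of $e^k$ with $\nabla Y=-Y^3/\kappa_0$.

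By Lemma \ref{reson}, both $Y$ and $Y^3$ are additive. For a resonant pair this would give $Y(x)Y(y)Y(xy)=0$. So there are no resonant pairs, and $n=2$.

Now $\beta=4\cosh^2(dk/2)$, and $\nabla(w\beta)=0$ gives $\kappa=\varphi(u)\coth(dk/2)$ for some $\varphi\ne0$. Put $g=(A/\varphi)^2$. The equation $\nabla Y^{-2}=2/\kappa_0$ becomes $\p_ug=d\,\varphi g=2/\kappa_0$. So $g$ is a non-constant affine function of $u$, and $A^2=g\varphi^2$ is proportional to $1/g$. This means that $\varrho=1$.
\end{proof}

By \cite{LQWZ}, the manifold of charge $1$ does produce the Volterra hierarchy, through the negative flows of the $q$-deformed KdV hierarchy. The example of that paper is thus the only one of its kind in dimension one.

\section{Conclusion}

We have shown that the integrable scalar lattices with a genuinely nonlinear long wave limit fall, in all orders, into three families: the discrete Burgers, the Bogoyavlensky and the discrete Sawada--Kotera hierarchies. In the dispersive case the spectral curve of the Lax operator is recovered from the resonances of the equation, without any assumption on the existence of a Lax pair.

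Three questions are not settled here. First, our equivalence is that of the Dubrovin--Zhang theory, given by formal series in $\ve$. We do not prove that it can be realized by a chain of finite difference substitutions. Second, conditions (C1) and (C2) exclude the linearly degenerate lattices, and also those that are singular on constants, such as the elliptic Volterra lattice in Yamilov's list. Third, for lattices with several unknown functions, such as the Toda and the Ablowitz--Ladik lattices, there are several linear waves for each wave number. The argument that forces the type $A$ does not apply to them, and we expect other root systems to appear.

\end{document}
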